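# Infinitely many exotic complex curves with the same boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every g ≥ 2 we construct a transverse knot in S³ that bounds infinitely many complex curves of genus g in B⁴ which are topologically isotopic but pairwise inequivalent under diffeomorphisms of B⁴. The curves come from a loop of links obtained by moving roots of a polynomial. This loop acts with infinite order on integral Khovanov homology, and a single homology class distinguishes all the curves.

## 1. Introduction

Smooth surfaces in B⁴ are *exotic* if they are isotopic through homeomorphisms but not through diffeomorphisms. Can one transverse knot bound infinitely many pairwise exotic complex curves? To my knowledge this has been open, even for symplectic surfaces in B⁴. The best previous results are the following.

- Hayden [H] constructed exotic pairs of complex curves of every genus, and noted that his construction extends to arbitrarily large *finite* collections. Hayden and Sundberg [HS] detected exotic pairs with Khovanov homology.
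- Juhász, Miller and Zemke [JMZ] constructed infinite exotic families of smooth surfaces by twisted rim surgery. Their obstruction cannot distinguish complex curves [H, HS]. Ren and Zhan [RZ] proved that Khovanov homology cannot detect rim surgery, or any "local annulus replacement".
- Baykur and Van Horn-Morris [BV] found infinitely many complex curves with the same transverse boundary. These are topologically distinct.
- Hayden, Kim, Miller, Park and Sundberg [HKMPS] used Seiberg–Witten theory to distinguish infinitely many Seifert surfaces of a link in B⁴ rel boundary. These are isotopic once the boundary may move.

**Theorem 1.** *For every g ≥ 2 there are a braid β, whose closure is a hyperbolic knot K, and connected genus g surfaces S₁, S₂, … ⊂ B⁴ bounded by K, with these properties.*

*(a) Each Sᵢ is a positive braided surface with boundary braid β. Hence it is smoothly isotopic to the intersection of B⁴ with a smooth complex algebraic curve, and the boundaries of these curves are transversely isotopic.*

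*(b) The Sᵢ are topologically ambiently isotopic rel boundary.*

*(c) For i ≠ j, no diffeomorphism of B⁴ carries Sᵢ to Sⱼ. In fact their exteriors are not diffeomorphic.*

*(d) There is one class in Kh(K;ℤ) on which the maps Kh(Sᵢ): Kh(K;ℤ) → ℤ take pairwise different absolute values.*

By (d) and [RZ, Theorem 1], applied to mirror images, no two Sᵢ are related by local annulus replacements. By (b) and (c), the exteriors are infinitely many homeomorphic, pairwise non-diffeomorphic compact orientable 4-manifolds. Such families are known from gauge theory, but our proof uses no gauge theory or Floer theory. Proofs of that kind were given for exotic pairs in [RW, N]. We do not treat genus 0 or 1.

**Method.** Waldron [W] encodes a link cobordism as a map from a disc to the space of polynomials, holomorphic near the discriminant, and attaches to it a map on symplectic Khovanov homology. Motions of the roots then act by monodromy. Section 5 puts our surfaces in this form, starting from the polynomials z³(u−z)² − c. We use combinatorial Khovanov homology so that we can compute over ℤ. Interchanging two of the five roots gives a monodromy M with

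±M ± M⁻¹ = 2.

This relation turns one pair of distinguishable surfaces into infinitely many. It rests on a skein relation of Grigsby, Licata and Wehrli [GLW]. The initial pair consists of the two annuli underlying the main example of [HKMPS].

## 2. Khovanov homology

We use integer coefficients and the Frobenius algebra ℤ[x]/(x²). A merge sends x⊗x to 0, a split sends x to x⊗x, and a death sends x to 1. Orientations affect only grading shifts, which we suppress. A surface S ⊂ B⁴ is read from the boundary inward, so it gives a map Kh(S): Kh(∂S) → ℤ. Seifert surfaces are pushed into B⁴ when necessary.

We use the following results.

**(K1)** Up to sign, cobordism maps are invariant under isotopy rel boundary [J, BN, MWW]. For tangles this holds up to chain homotopy [BN].

**(K2)** A grading-preserving self homotopy equivalence of the complex of a braid is homotopic to ±id [BN, §8].

**(K3)** Adding a disjoint torus to a cobordism, possibly linked with it, multiplies its map by ±2 [GL, Corollary 1.3].

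**(K4)** For a ribbon concordance from K₀ outward to K, the inward map Kh(K) → Kh(K₀) is onto [LZ].

**(K5)** Let ψ be the oriented smoothing of a closed braid, with every circle labelled x. A positive braided surface bounded by the braid sends ψ to ±1 [P], [HS, Theorem 1.3].

We also use the formulas for Reidemeister maps from [BN], up to sign.

- If the 0-smoothing of a kink splits off a circle, the map removing the kink is the death of that circle.
- The map removing a bigon is nonzero on two smoothings. On one it is the identity. On the other, where the bigon becomes a small circle, it is the death of that circle together with a saddle. The map creating a bigon is the reverse.

Call a smoothing s of a diagram *good* if every 0-smoothed crossing touches two different circles. Labelling all its circles x then gives a cycle v(s), because every term of its differential merges two x-labelled circles.

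## 3. The monodromy relation

The next lemma is due to [GLW, §7] for cables of knots. We need it with other components present, as in [RZ], so we include a proof.

**Lemma 2.** *Suppose a link meets a solid torus J×D² in J×{two points}. Let τ and e be the self-cobordisms that are products outside the solid torus and are, respectively, J×(half twist) and J×(cap followed by cup) inside it. Then*

Kh(τ) = ±id ± Kh(e).

*Proof.* Draw the two components as blackboard parallels. A movie for τ has three stages:

1. Create two crossings c, c′ between the parallels by a Reidemeister II move.
2. Slide c once around J, by planar isotopies and Reidemeister III moves.
3. Cancel c against c′ from the other side.

Consider one of these Reidemeister III moves T → T′. The complex of T is the cone of the saddle map between the complexes of T₀ and T₁, the smoothings of T at c. The same holds for T′. Moving the third strand across gives homotopy equivalences fᵢ from the complex of Tᵢ to that of T′ᵢ. By (K1), these commute with the saddles up to sign and homotopy.

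There is therefore a triangular map between the cones with diagonal entries f₀ and ±f₁. It is a grading-preserving homotopy equivalence. By (K2) it is homotopic, up to sign, to the Reidemeister III map, so we may use it in place of that map.

The map of stage 2 now preserves the smoothing at c′ and is triangular with respect to the smoothing at c. Its diagonal entries are, up to sign, the maps of the smoothed movies. Stages 1 and 3 involve only two smoothings of (c,c′): both parallel, or both turned back. So only the corresponding two diagonal entries contribute.

The movie with both smoothings parallel is the identity. The other movie makes a saddle between the parallels and a birth in the gap. The new circle lengthens along J while the old one shortens and dies, and a final saddle closes the gap. This cobordism is isotopic to e. ∎

Let the circle act on S³ ⊂ ℂ² by λ·(z,w) = (λ²z, λ⁻³w). The action is free where zw ≠ 0, and the quotient map there is

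π = (θ,r): S³∖{zw=0} → (ℝ/2πℤ)×(0,1), with θ = arg(z³w²) and r = |w|².

Put p = (0,1/4), q = (0,3/4) and L = π⁻¹{p,q}. For k ∈ ℤ, let γₖ be the image of the straight segment from (2πk,1/4) to (0,3/4). Then

Aₖ = π⁻¹(γₖ)

is a Seifert annulus for L, which we orient as ∂A₀.

Moving p once around the circle r = 1/4 gives a loop of links, which extends to an ambient isotopy carrying Aₖ to Aₖ₊₁. Let M be the automorphism of Kh(L) induced by its trace, read in the direction for which

Kh(Aₖ₊₁) = ±Kh(Aₖ)∘M. (1)

**Proposition 3.** *For some choice of signs, ±M ± M⁻¹ = 2·id.*

*Proof.* Fix a small η > 0. Keep q fixed, and consider the following movie of points on the circle r = 1/4, starting from p at angle 0.

1. Create a pair of points at angles η and 2η.
2. Move the second of these in the positive direction to angle 2π−η.
3. Apply a tangle X to the points now at angles −η and 0.
4. Cap off the points at angles 0 and η.
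5. Move the remaining point from −η to 0.

The preimage of this movie under π is a self-cobordism C(X) of L.

If X is the identity, the points trace one embedded arc in the cylinder {r=1/4}×[0,1], which winds once in the positive direction. If X is a cap followed by a cup, they trace one embedded arc which winds once in the negative direction. These two cobordisms therefore induce ±M and ±M⁻¹, in some order.

If X is a half twist, the points trace an arc isotopic to {p}×[0,1] and a disjoint closed curve. Then C(X) is L×[0,1] together with a torus, so it induces ±2·id by (K3). Now apply Lemma 2 to step 3. ∎

## 4. An explicit class

The union γ₀∪γ₁ is an essential simple closed curve in the quotient annulus. So A₀∪A₁ is isotopic to the Clifford torus r = 1/2, cut into two annuli by two parallel (2,−3) curves. Hence L has the diagram

D = closure of ρ⁶, where ρ = σ₁⁻¹σ₂⁻¹σ₃⁻¹ ∈ B₄.

Read braids from left to right, and number the levels between the six factors cyclically. At each level the torus meets the transverse disc in a circle through the four strands. This circle consists of arcs [12], [23], [34] and [41]. The braid ρ rotates it by one step. After shifting the numbering of the levels if necessary:

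- A₁ contains [23] and [41] at even levels, and [12] and [34] at odd levels;
- A₀ contains the other arcs.

The 0-smoothing of σᵢ⁻¹ is the turn-back eᵢ, and its 1-smoothing is the identity. Define a smoothing s of D by smoothing each block ρ·ρ between consecutive even levels as

(1·e₂·e₃)(e₁·e₂·1).

This tangle consists of two nested turn-backs on each side. Thus s has six circles. At each even level ℓ there is an inner circle I(ℓ) through positions 2, 3 and an outer circle O(ℓ) through positions 1, 4.

In the block from level ℓ to level ℓ+2, the first e₂ touches I(ℓ) and O(ℓ). Both e₃ and e₁ touch O(ℓ) and O(ℓ+2). The last e₂ touches O(ℓ+2) and I(ℓ+2). So s is good. Put

yₖ = |Kh(Aₖ)(v(s))|.

The following is an integral version, for the annuli, of the mod 2 distinction in [HKMPS].

**Lemma 4.** *y₀ = 0 and y₁ = 1.*

*Proof.* A movie for A₀ can begin with the saddle along [12] at level 0. This merges I(0) with O(0), so y₀ = 0.

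For A₁, first make the twelve saddles along its arcs at all six levels. At each even level make the saddle along [23] first, so that the saddle along [41] is planar too. The diagram falls apart into six plats, of two types.

- Type 1 is ρ, closed on the left by the caps (14), (23) and on the right by (12), (34). Its smoothing is (1,e₂,e₃).
- Type 2 is the rotation of type 1 by π in the plane, with the rotated smoothing (e₁,e₂,1).

Each smoothed plat has three circles. The twelve saddles have thus raised the number of circles from 6 to 18. So every saddle was a split, and all 18 circles are labelled x.

In a plat of type 1, the crossing σ₃⁻¹ and the right cap (34) form a kink whose 0-smoothing splits off a circle. Removing the kink contributes ±1. The remaining two crossings and the left cap (23) bound a bigon, which is a small circle in our smoothing. Removing the bigon kills this circle and splits the one remaining circle. The result is ±x⊗x on a crossingless two-component unlink. The same holds for type 2.

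What remains of A₁ is twelve disjoint discs in S³. In B⁴ these are isotopic rel boundary to the standard discs [Li]. They send the tensor product of twelve copies of x to ±1. ∎

**Proposition 5.** *We have y₀ < y₁ < y₂ < ⋯. In particular, M has infinite order.*

*Proof.* Equation (1) and Proposition 3 give 2yₖ ≤ yₖ₊₁ + yₖ₋₁. So the differences yₖ₊₁ − yₖ are nondecreasing. By Lemma 4, y₁ − y₀ = 1. ∎

## 5. Positive braided surfaces

Let f be a smooth map from a closed disc to the space of monic polynomials of degree n. Suppose that f meets the discriminant only at interior points of the disc, transversely in its smooth stratum, and is holomorphic near those points. These are the admissible maps of [W]. The surface

{(u,z) : f(u)(z) = 0},

inside a bidisc with rounded corners, is a *positive braided surface*. Equivalently, it is given by a factorization of its boundary braid into conjugates of σ₁.

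By Rudolph [R1, R2], such a surface is isotopic through braided surfaces to a piece of a smooth algebraic curve. After shrinking the z coordinate, this piece can be cut out by the round ball. Its boundary is the transverse link represented by the braid. See also [H, §4].

The class of positive braided surfaces is preserved by split union, and by adding any of the following in a collar: the trace of an isotopy of closed braids, the birth of a new strand, or a positive half twist along an arc in a page.

**Lemma 6.** *L can be identified with a closed 5-braid so that every Aₖ is isotopic rel boundary to a positive braided surface.*

*Proof.* Put u = z+w and ε = 1/1000. Consider the bidisc 𝔹 = {|u| ≤ 1, |z| ≤ 2}. Round its corners and identify it radially with B⁴. For |c| = ε, let C(c) be the curve z³w² = c, that is,

z³(u−z)² − c = 0.

For |u| ≤ 1 all five roots satisfy |z| < 2. There are five simple branch points, at u⁵ = 3125c/108, and they lie in |u| < 1. So C(c)∩𝔹 is a positive braided surface.

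Let |u| = 1. On each of the circles |z| = 1/2 and |u−z| = 1/2 we have |z³(u−z)²| ≥ 1/32 > ε. By Rouché's theorem, two roots have |w| < 1/2 and three have |z| < 1/2. Call the corresponding parts of the boundary L₁(c) and L₂(c). Their radial projections to S³ lie in r < 1/2 and r > 1/2 respectively.

Radial projection maps C(c) diffeomorphically onto the open annulus {θ = arg c}. Along a component of L₁(c), the winding number of z equals that of u, which is nonzero. So the component is essential in this annulus, and hence is isotopic to an orbit. Since z winds twice along an orbit, L₁(c) is connected. The same argument with w shows that L₂(c) is a single essential curve.

Therefore C(ε)∩𝔹 is a radial push-in of the annulus between these two curves. After an isotopy within {θ = 0}, it is A₀.

Now consider the loop of closed braids

L₁(ε·exp(2πit)) ∪ L₂(ε), 0 ≤ t ≤ 1.

Its moving component is an essential curve in the annulus {θ = 2πt, r < 1/2}. The space of essential simple closed curves in an open annulus is contractible, so this loop is homotopic to the loop of Section 3. Adding its trace k times to A₀ gives Aₖ. ∎

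A full twist in an oriented band is called *positive* if the two edges, oriented as the boundary, cross positively.

**Lemma 7.** *Let α be an embedded arc meeting a closed braid exactly in its endpoints. Every oriented band with core α and sufficiently many positive twists gives a cobordism that is isotopic to a composite of births of strands and positive half twists.*

*Proof.* We first put α in arc position, following [Cr]. Use cylindrical coordinates about the braid axis, with angle φ and height h, and project to the (φ,h) cylinder. Isotope α to a staircase. Its segments alternate between those with φ constant, at distinct angles, and those with h constant, at distinct heights. It begins and ends with the first kind and contains at least one of the second kind.

Arrange that α crosses the braid only along segments of the first kind. At each self-crossing of α, arrange by a local rotation that the segment of the second kind is nearer the axis. Now pull all segments of the second kind into the axis. Then α is a chain of arcs in distinct pages, joined at distinct points of the axis.

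Put a small horizontal disc at each of these points. This is the birth of a strand. Insert a positive half twist along each arc of the chain. The discs and half-twisted bands together form one oriented band with core α.

Next replace one of the discs by a stack of 2j+1 discs, with j ≥ 1. Join consecutive discs by positive bands lying alternately in two opposite pages. Attach the incoming band to the bottom disc and the outgoing band to the top disc.

Increasing j by one inserts two discs and two bands. Without their half twists these would form a Z-shaped pleat, which can be flattened. So the effect is to add two half twists to the band along α. They have the same handedness as those in the annulus formed by two discs and two positive bands. That annulus is bounded by the positive Hopf link. Hence each increase of j adds one positive full twist. ∎

**Lemma 8.** *Let s be a good smoothing of a diagram. Attach an oriented band, drawn in one region of the diagram, with m ≥ 2 positive half twists. Then the new diagram has a good smoothing s′ such that the cobordism cutting the band sends v(s′) to ±v(s).*

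*Proof.* Extend s by the 0-smoothing at the m new crossings. These crossings are positive and the edges of the band are antiparallel, so each smoothing cuts across the band. Thus s′ consists of s and m−1 small circles. Each new crossing touches a small circle and a different circle, so s′ is good.

Cut the band at one foot. This saddle splits off one more circle, labelled x. Removing the resulting m kinks kills the m small circles, each with coefficient ±1. ∎

## 6. Three topological lemmas

Write S#T² for a surface S with a trivial handle added.

**Lemma 9.** *The surfaces Aₖ#T² are all smoothly isotopic rel boundary in B⁴.*

*Proof.* As in Section 4, Aₖ∪Aₖ₊₁ bounds a solid torus V in S³. Remove from V a thin neighbourhood of its core and of a radial arc from the core to Aₖ. The result is

Q ≅ (∂V∖disc)×[0,1].

Let S be the closure of ∂Q∖Aₖ₊₁. By construction, S is Aₖ with a tube attached.

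On the other hand, ∂V∖disc is Aₖ₊₁ with one band attached. So Q is a collar of Aₖ₊₁ with one 1-handle attached, and S is also isotopic rel L to Aₖ₊₁ with a tube attached.

The complement of a connected pushed-in Seifert surface has fundamental group ℤ, generated by a meridian. Every oriented tube on such a surface is trivial [Bo]. Hence Aₖ#T² and Aₖ₊₁#T² are both isotopic to S. ∎

Let F be the standard genus one Seifert surface of the untwisted positive Whitehead double of the right-handed trefoil. Pushed in, it is a positive braided surface [R3]. Its boundary has Alexander polynomial 1. By Freedman's theorem [FQ], ∂F bounds a locally flat disc Δ whose complement has fundamental group ℤ. We take Δ to be a smooth product near its boundary, and we form Δ#T² in that collar.

**Lemma 10.** *F and Δ#T² are topologically ambiently isotopic rel boundary.*

*Proof.* We use [CP, Theorem 1.3]. For a knot with Alexander polynomial 1, it says that two locally flat surfaces in B⁴ of equal genus with knot group ℤ are ambiently isotopic rel boundary if their exteriors have isometric ℤ[t,t⁻¹]-valued intersection forms.

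For Δ#T², the form has rank two, zero diagonal, and off-diagonal entries t−1 and t⁻¹−1 [CP, §1.4]. For a pushed-in Seifert surface with Seifert matrix G, the form is (1−t)G + (1−t⁻¹)Gᵀ [Ko]. In a suitable basis, the Seifert matrix of F has one off-diagonal entry 1 and all other entries 0. The two forms agree after negating one basis vector. ∎

**Lemma 11.** *Let K₀ be a knot and U an unknot split from it. There is an arc α from K₀ to U such that all but finitely many oriented band sums along α are hyperbolic knots.*

*Proof.* We use two results of Myers [M, Theorem 1.1 and Lemma 2.1]. A compact orientable Haken manifold other than a ball is *excellent* if its boundary is incompressible and it contains no essential annulus or torus.

1. In a compact connected orientable 3-manifold without sphere boundary components, every proper arc is homotopic rel endpoints to an arc with excellent exterior.
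2. Suppose that cutting Y along a surface P of negative Euler characteristic gives an excellent manifold E. If the two copies of P and the rest of ∂E are incompressible in E, then Y is excellent.

Apply (1) in the exterior of K₀∪U. This gives an arc α for which the exterior E of K₀∪α∪U is excellent.

Let K′ be a band sum along α, and let c be a small circle around the band. Let Y be the exterior of K′∪c. The disc bounded by c gives a pair of pants P ⊂ Y. Stretching a neighbourhood of this disc along the whole band shows that Y cut along P is E.

The complement in ∂E of the two copies of P consists of three annuli, whose cores are meridians of K₀, α and U. These curves are essential in ∂E, and ∂E is incompressible. So Y is excellent by (2), and it is hyperbolic by Thurston's theorem for Haken manifolds.

The exteriors of the other band sums are the 1/j Dehn fillings of Y along c. All but finitely many are hyperbolic, by Thurston's Dehn surgery theorem. ∎

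## 7. Proof of Theorem 1

**Construction.** For k ≥ 0, take the split union of Aₖ and g−1 copies of F. By Lemma 6, these are positive braided surfaces with a common boundary braid. Draw their boundary as D together with g−1 closed braid diagrams of ∂F. The cycle

v(s)⊗ψ⊗⋯⊗ψ

comes from a good smoothing. By (K5), the k-th surface sends it to ±yₖ.

Attach g bands in succession, each drawn in a region of the current diagram. The first g−1 join the copies of ∂F to L. The last joins the two remaining components. Give each band enough positive twists for Lemmas 7 and 8 to apply. All these choices are independent of k.

We obtain connected positive braided surfaces Σ′ₖ with a common boundary knot K₀. Their Euler characteristic is −(g−1)−g = 1−2g, so their genus is g. By Lemma 8, there is a class v′ ∈ Kh(K₀) with |Kh(Σ′ₖ)(v′)| = yₖ for all k ≥ 0.

Finally, add a split disc with boundary U, and join U to K₀ by a band along the arc of Lemma 11. With enough positive twists, the new boundary K is hyperbolic and Lemma 7 applies. We obtain positive braided surfaces Σₖ of genus g, all with the same boundary braid β. This gives (a).

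The last step added a fixed ribbon concordance. By (K4), v′ lifts to a class v ∈ Kh(K), and

|Kh(Σₖ)(v)| = yₖ.

Proposition 5 now gives (d). In particular, no two Σₖ are smoothly isotopic rel boundary.

**Topological isotopy.** The pieces Aₖ and one chosen copy of F lie in disjoint 4-balls. Outside the first ball, Σₖ is independent of k.

By Lemma 10, a topological ambient isotopy supported in the second ball replaces F by Δ#T². Slide the trivial handle from the collar of Δ, through the smooth part of the surface, onto Aₖ. The result is Σₖ with F replaced by Δ and with Aₖ replaced by Aₖ#T². By Lemma 9, its isotopy class rel boundary is independent of k. This proves (b).

**Smooth inequivalence.** Since K is hyperbolic, the group π₀Diff(S³,K) is finite, say of order n. We claim that at most n of the pairs (B⁴,Σₖ) lie in any one diffeomorphism class.

Suppose n+1 of them do. Choose diffeomorphisms from one of them to each of the n+1. Two of these restrict to the same class in π₀Diff(S³,K). So for some k ≠ l there is a diffeomorphism Φ: (B⁴,Σₖ) → (B⁴,Σₗ) whose restriction to (S³,K) is isotopic to the identity. After a modification in a collar, Φ is the identity near ∂B⁴.

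Conjugate Φ by an isotopy that shrinks B⁴ into a small ball disjoint from Σₖ, and extend by the identity. This is an isotopy rel boundary from Φ to a diffeomorphism that fixes Σₖ. So Σₗ and Σₖ are smoothly isotopic rel boundary, a contradiction.

Hence there is an infinite subsequence S₁, S₂, … of the Σₖ for which the pairs (B⁴,Sᵢ) are pairwise non-diffeomorphic.

**The exteriors.** The boundary of the exterior of Sᵢ is the union of the exterior of K and Sᵢ×S¹. These are its JSJ pieces: one is hyperbolic and the other is Seifert fibred.

A diffeomorphism from the exterior of Sᵢ to that of Sⱼ can therefore be isotoped to carry Sᵢ×S¹ to Sⱼ×S¹. By Waldhausen's uniqueness theorem for Seifert fibrations, it can be made to preserve the circle fibres. Since Diff(S¹) deformation retracts to O(2), it can be made orthogonal on each fibre. It then extends over the normal disc bundles to a diffeomorphism (B⁴,Sᵢ) → (B⁴,Sⱼ). Thus i = j, which proves (c). ∎
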